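\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\text{mod}\,\,#1)}
\def\bfk{{\mathbf k}} \def\bfy{{\mathbf y}}
\def\A{{\mathbb A}} \def\E{{\mathbb E}} \def\Q{{\mathbb Q}}
\def\R{{\mathbb R}} \def\Z{{\mathbb Z}}
\def\cL{{\mathcal L}} \def\cM{{\mathcal M}} \def\cF{{\mathcal F}}
\def\cP{{\mathcal P}} \def\cT{{\mathcal T}}
\def\grS{{\mathfrak S}} \def\grs{{\mathfrak s}}
\def\ad{{\rm ad}\,} \def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}

\begin{document}
\title[Two squares and two cubes]{On Waring's problem: the asymptotic formula\\ for two squares and two cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} Assuming the Riemann Hypothesis for Dirichlet and modular $L$-functions, we prove the Hardy-Littlewood asymptotic formula for sums of two squares and two cubes, with or without further powers. Unconditionally, we show that a large integer $n$ has at least $n^{1/2-\eps}$ such representations.\end{abstract}
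\maketitle

\section{Introduction}
When the reciprocals of the exponents in a sum of mixed powers add up to $\beta$, one expects a large integer $n$ to be represented in roughly $n^{\beta-1}$ ways. Square-root cancellation on the minor arcs would confirm this only for $\beta>2$. We are concerned here with the equation
\begin{equation}\label{1.1}
x_1^2+x_2^2+x_3^3+x_4^3+\sum_{j=1}^ty_j^{k_j}=n,
\end{equation}
whose solubility was studied by Golubeva \cite{Gol} and Wooley \cite{Woo}. Let $R_\bfk(n)$ count its solutions in natural numbers. In the hardest case $t=0$, where $\beta=\frac53$, we write simply $R(n)$. Put $S_k(q,a)=\sum_{x=1}^qe(ax^k/q)$, and define
$$\grS_\bfk(n)=\sum_{q=1}^\infty q^{-4-t}\sum_{\substack{a=1\\ (a,q)=1}}^qS_2(q,a)^2S_3(q,a)^2\prod_{j=1}^tS_{k_j}(q,a)\,e(-an/q),$$
again omitting the suffix when $t=0$. In this paper GRH denotes the Riemann Hypothesis for Dirichlet $L$-functions \emph{and} for the $L$-functions of holomorphic newforms with trivial character. This is a stronger hypothesis than the one given the same name in \cite{Woo}.

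\begin{theorem}\label{theorem1.1}
Assume GRH. There are absolute constants $\delta,C>0$ such that
$$R(n)=\frac{\Gamma(\frac32)^2\Gamma(\frac43)^2}{\Gamma(\frac53)}\grS(n)n^{2/3}+O\bigl(n^{2/3}(\log n)^{-\delta}\bigr)$$
for all large $n$, and $\grS(n)\gg(\log\log n)^{-C}$.
\end{theorem}

For two squares and three cubes, where $\beta=2$, solubility is due to Linnik \cite{Lin} and the asymptotic formula to Hooley \cite{Hoo}. When $\bfk=(6,6)$, Wooley \cite{Woo2} showed that the asymptotic formula fails for at most a very thin set of $n$. The earlier results for general $\bfk$ concern solubility, and are expressed in terms of $\gamma(\bfk)=\prod_j(1-1/k_j)$. Under the Riemann Hypothesis for Dirichlet $L$-functions, Wooley \cite[Theorem 1.2]{Woo} solved (\ref{1.1}) for large $n$ when $\gamma(\bfk)<\frac{12}{17}$. He did so unconditionally when $\gamma(\bfk)<\frac{74}{105}$ and some $k_j$ is odd. Waibel \cite{Wai} raised these constants to $\frac{28}{39}$ and $\frac{58}{81}$. With the Ramanujan Conjecture in weight $\frac32$ the limit becomes $\frac56$ (see \cite[Theorem 1.5]{Woo}). Theorem \ref{theorem1.1} gives an asymptotic formula with no restriction on the exponents.

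\begin{theorem}\label{theorem1.2}
Assume GRH. Let $t\ge1$ and $k_1,\ldots,k_t\ge2$, and put $\beta=\frac53+\sum_j1/k_j$. Then $\grS_\bfk(n)\asymp_\bfk 1$, and
$$R_\bfk(n)=\frac{\Gamma(\frac32)^2\Gamma(\frac43)^2\prod_j\Gamma(1+1/k_j)}{\Gamma(\beta)}\grS_\bfk(n)n^{\beta-1}+O_\bfk\bigl(n^{\beta-1}(\log n)^{-\delta}\bigr).$$
\end{theorem}

We are unable to remove GRH from these formulae. Without any hypothesis we obtain a lower bound that falls short of the expected order by a factor $n^{1/6+\eps}$.

\begin{theorem}\label{theorem1.3}
For each $\eps>0$ and all large $n$, one has $R(n)\gg_\eps n^{1/2-\eps}$. Consequently $R_\bfk(n)\gg_{\bfk,\eps}n^{\beta-7/6-\eps}$ for every $\bfk$.
\end{theorem}

Following Linnik and Golubeva, we fix $x_3+x_4$, which leaves a ternary quadratic form of level about $n^{1/3}$. When $t=0$ there are no spare variables with which to lower this level, and the Lindel\"of Hypothesis bounds the error only by $n^\eps$ times the main term. However, Waldspurger's formula bounds the error by a sum of products of three different central $L$-values, and these are seldom large simultaneously. In \S\S2--5 we use this to save a power of $\log n$. The use of fractional moments to gain a logarithm in sums of toric periods is due to Blomer and Brumley \cite{BB}, and rests on a method of Soundararajan \cite{Sou}. Our argument may be viewed as a level-aspect counterpart of the work of Chatzakos, Cherubini, Lester and Risager \cite{CCLR} on the hyperbolic circle problem. A similar product of $L$-values occurs in Humphries and Radziwi\l\l\ \cite{HR}.

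Theorem \ref{theorem1.3} is proved by a separate argument in \S\S6 and 7. It develops Golubeva's idea of forcing a large square factor into the integer to be represented.

Throughout, $n$ is large, $X=n^{1/3}$ and $\cL=\log n$. The letter $C$ denotes an absolute constant and $\eps$ an arbitrarily small positive number, and both may change from line to line. We write $\chi$ for the non-principal character modulo $4$. For $1\le m\le n^C$ we often use the bounds
$$\sum_{p|m}1/p\ll\log\log\cL\quad\text{and}\quad\sum_{p|m}p^{-1/2}\ll\cL^{1/2}.$$

\section{Quadric fibres: preliminaries}
We assume GRH in \S\S2--5. In particular, for non-principal real characters $\psi$ of modulus at most $n^C$ one has, uniformly in $y>0$,
\begin{equation}\label{2.1}
\sum_{p\le y}\frac{\psi(p)}{p}\ll\log\log\cL\quad\text{and}\quad\sum_{q\le y}\frac{\psi(q)}q=L(1,\psi)+O(n^\eps y^{-1/4}).
\end{equation}

For $1\le s<(4n)^{1/3}$, write $N=4n-s^3$ and
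$$\Phi_s(u)=n-u^3-(s-u)^3=\tfrac14\bigl(N-3s(2u-s)^2\bigr).$$
Let $r(s)$ be the number of integral solutions of
\begin{equation}\label{2.2}
x_1^2+x_2^2=\Phi_s(u)
\end{equation}
with $0<u<s$. Only $O(n^\eps)$ of these have $x_1x_2=0$, so
\begin{equation}\label{2.3}
R(n)=\tfrac14\sum_sr(s)+O(X^{1+\eps}).
\end{equation}
The $p$-adic density of (\ref{2.2}) is $\beta_p=\int_{\Z_p}\kappa_p(\Phi_s(u))\,du$, where
$$\kappa_p(m)=(1-\chi(p)/p)\sum_{0\le j\le v_p(m)}\chi(p)^j\quad(p>2),$$
and $\kappa_2(m)$ is $2$ or $0$ according as $m$ is a norm from $\Q_2(i)$ or not. Let $\eta$ be the quadratic character of $E=\Q(\sqrt{-3sN})$. Then $\beta_p=1+\eta(p)/p$ for $p\nmid6sN$. We put $\grs(s)=\prod_p\beta_p$ and $l(s)=\min\{s,\sqrt{N/(3s)}\}$, and define
$$\rho(s)=\pi l(s)\grs(s)\quad\text{and}\quad\rho^*(s)=\pi\sqrt{N/(3s)}\,\grs(s).$$
These are the expected numbers of solutions of (\ref{2.2}) with and without the constraint $0<u<s$.

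\begin{lemma}\label{lemma2.1}
One has $\grs(s)\ll\tau((s,n))\cL^\eps$ and $r(s)\ll X\tau((s,n))\cL^\eps$.
\end{lemma}

\begin{proof} Write $\Phi_s=c\Psi$ with $\Psi$ primitive, so that $c|3(s,n)$. The number $\varrho_\Psi(p^j)$ of roots of $\Psi$ modulo $p^j$ is $O(p^{\lfloor j/2\rfloor})$. Hence $\beta_p\le(v_p(c)+1)(1+O(1/p))$, and the first bound follows from (\ref{2.1}).

Let $F$ be the multiplicative function equal to $\tau$ on powers of primes dividing $c$, and to $1*\chi$ on other prime powers. For $m\ge 1$, the integer $cm$ has at most $4\tau(c)F(m)$ representations as a sum of two squares. Henriot's bound \cite[Corollary 2]{Hen}, which is uniform for multiplicative $0\le F\le\tau$ and primitive quadratic polynomials of height at most $X^C$, gives
$$\sum_{\substack{0<u<2X\\ \Psi(u)\ne0}}F(|\Psi(u)|)\ll X\prod_{p|6sN}\Bigl(1+\frac1p\Bigr)^C\exp\Bigl(\sum_{p\le X}\frac{(F(p)-1)\varrho_\Psi(p)}p\Bigr).$$
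For $p\nmid6sN$ the last numerator is $\chi(p)+\eta(p)$, and (\ref{2.1}) applies again.
\end{proof}

Given $s$, call a prime $p$ \emph{bad} if $p|6$ or $p^2|s$. Let $b$ be the largest divisor of $6sN$ composed of bad primes, and let $h^2$ be the largest square dividing $6sN/b$. Put $Z=\cL^{\delta_0}$, where $\delta_0>0$ is a small constant to be chosen in \S5. We call $s$ \emph{typical} if
$$b\le Z^7,\quad\tau(h)\le Z,\quad s>n^{1/4},$$
and $s$ has a prime factor which is not bad and does not divide $n$.

\begin{lemma}\label{lemma2.2}
The sum of $r(s)+\rho(s)$ over atypical $s$ is $O(X^2Z^{-1/5})$.
\end{lemma}

\begin{proof} Since $\sum_s\tau((s,n))^2\ll X\cL^\eps$, it suffices by Lemma \ref{lemma2.1} and Cauchy's inequality to show that there are $O(XZ^{-1/2})$ atypical $s$. The last two conditions fail for $O(n^{1/4})$ values of $s$. Let $\varrho(d)$ count the solutions of $s^3\equiv4n\mmod d$. Then $\varrho(p^j)\le3p^{\lfloor2j/3\rfloor}$ always, and $\varrho(p^j)\le3$ when $p\nmid6n$.

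Let $b_0$ be the part of $6s$ composed of bad primes. As $6b_0$ is squarefull, one has $b_0>Z$ for $O(XZ^{-1/2})$ values of $s$. If $b_0\le Z$ and $b>Z^7$, then $N$ has a divisor $d|b_0^\infty$ with $Z^6<d\le Z^7$. There are $O(Z^{1+\eps})$ such $d$ in all, and each accounts for $O(XZ^{-2+\eps})$ values of $s$.

Finally, $h$ divides $(s,n)m$, where $m^2$ is the largest square dividing $N$. By the inequality $\tau(m)^2\ll\sum_{d|m,\,d^4\le m}\tau(d)^C$ (see \cite{Lan}),
$$\sum_s\tau(m)^2\ll X\sum_d\tau(d)^C\varrho(d^2)d^{-2}\ll X\cL^\eps.$$
Thus $\sum_s\tau(h)\ll X\cL^\eps$, which completes the proof.
\end{proof}

Write $\grS(m)=\sum_qA(q;m)$. The bounds $S_2(q,a)\ll q^{1/2}$ and $S_3(q,a)\ll q^{2/3}$, together with the expression of $S_3(p,a)$ by Gauss sums (see \cite[Chapter 4]{Vau}), give
\begin{equation}\label{2.4}
A(p;m)\ll(p,m)^{1/2}p^{-3/2}\quad\text{and}\quad A(p^j;m)\ll p^{-2j/3}.
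\end{equation}
Hence
\begin{equation}\label{2.5}
\sum_qq^{1/8}|A(q;m)|\ll\exp(C\cL^{1/8})\quad(1\le m\le n).
\end{equation}
The Euler factor of $\grS(m)$ at $p$ is $\iint\kappa_p(m-u^3-v^3)\,du\,dv$. It is bounded below by an absolute positive constant. Indeed, the argument is a unit on a set of measure at least $\frac12$ when $p>2$, and is $1$ modulo $4$ on a set of measure at least $\frac18$ when $p=2$. With (\ref{2.4}), this shows that $\grS(n)\gg(\log\cL)^{-C}$.

\begin{lemma}\label{lemma2.3}
One has $\sum_s\rho(s)=\pi\Gamma(\frac43)^2\Gamma(\frac53)^{-1}\grS(n)X^2+O(X^{2-1/40})$.
\end{lemma}

\begin{proof} We have $\beta_p=\sum_jB(p^j;s)$, where
$$B(q;s)=q^{-3}\sum_{\substack{a=1\\ (a,q)=1}}^qS_2(q,a)^2\sum_{u=1}^qe(-a\Phi_s(u)/q).$$
This is bounded, multiplicative in $q$, and periodic modulo $q$ in $s$ with mean $A(q;n)$. Evaluation of the Gauss sums shows that $B(p^j;s)\ll(p^j,s)^{1/2}p^{-j/2}$, that $B(p^j;s)=0$ unless $p^{j-1}|N$, and that $|B(p;s)|=1/p$ when $p\nmid6N$. Also $v_p(N)=v_p(4n)$ when $v_p(n)<v_p(s)$. It follows that
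$$\sum_j|B(p^j;s)|p^{j/4}\ll p^{v_p((s,n))/2}.$$
Therefore $B(q;s)$ is the Dirichlet convolution of $\eta(q)/q$ with a function $H$, supported on divisors of $(6sN)^\infty$, for which $\sum_q|H(q)|q^{1/4}\ll n^\eps(s,n)^{1/2}$. By (\ref{2.1}),
$$\grs(s)=\sum_{q\le X^{1/4}}B(q;s)+O\bigl((s,n)^{1/2}X^{\eps-1/16}\bigr).$$
Now $l$ is unimodal and $O(X)$, so $\sum_sl(s)B(q;s)=A(q;n)\int l(s)\,ds+O(qX)$. The integral is the area of the region $u,v>0$, $u^3+v^3<n$, namely $\Gamma(\frac43)^2\Gamma(\frac53)^{-1}X^2$. The lemma follows from (\ref{2.5}) and the bound $\sum_s(s,n)^{1/2}\ll X^{1+\eps}$.
\end{proof}

\section{A fractional moment}
Let $\eta\ne\chi$ be a primitive quadratic character of conductor at most $n^2$. For a newform $f$ of trivial character, with normalised Hecke eigenvalues $\lambda_f(m)$, put
$$\cM(f)=|L(\tfrac12,f)|\,|L(\tfrac12,f\otimes\chi)L(\tfrac12,f\otimes\eta)|^{1/2}.$$
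All $L$-functions are primitive and are taken without their gamma factors.

\begin{lemma}\label{lemma3.1}
Let $k\le\cL$ be even. Let $M=M_0M_1\le n$, with $M_1$ squarefree and coprime to $M_0$. Let $\cF$ be the set of newforms of weight $k$ and level $M$ having prescribed Atkin-Lehner signs at the primes dividing $M_1$. If $M\ge n^{1/10}$, then
$$\sum_{f\in\cF}\frac{\cM(f)}{L(1,\ad f)}\ll kM_0^2M_12^{-\omega(M_1)}\cL^{\eps-1/4}.$$
For smaller $M$ the sum is $O(Mn^\eps)$.
\end{lemma}

\begin{proof} The last assertion follows from the Lindel\"of bound and the estimate $L(1,\ad f)\gg n^{-\eps}$. Suppose then that $M\ge n^{1/10}$. Extend $\cF$ to an orthogonal basis of the subspace of $S_k(\Gamma_0(M))$ with the prescribed signs, consisting of eigenforms for the Hecke operators coprime to $M$. Let $\E$ denote summation over this basis with weights
$$2^{\omega(M_1)}\Gamma(k-1)(4\pi)^{1-k}|\widehat f(1)|^2\|f\|^{-2}.$$
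By the Rankin-Selberg method, the weight of $f\in\cF$ is $\gg2^{\omega(M_1)}\cL^{-\eps}/(kML(1,\ad f))$.

The projection onto our subspace is $2^{-\omega(M_1)}\sum_{d|M_1}\pm W_d$. Apply Petersson's formula for the pair of cusps $\infty$ and $W_d\infty$ (see \cite{DI}). There is a diagonal term only for $d=1$, and the remaining terms are bounded by
$$\sum_{\substack{c\equiv0\mmod{M/d}\\ (c,d)=1}}\frac{|S(\bar dm,1;c)|}{c\sqrt d}\Bigl|J_{k-1}\Bigl(\frac{4\pi\sqrt m}{c\sqrt d}\Bigr)\Bigr|\ll\frac{\sqrt m}{M}.$$
Here we used Weil's bound and $J_{k-1}(x)\ll x$. Thus
\begin{equation}\label{3.1}
\E\lambda_f(m)=1_{m=1}+O(\sqrt{m/M})\quad\text{for }(m,M)=1.
\end{equation}

Consider a sum $P=\sum(a_p\lambda_f(p)+b_p\lambda_f(p^2))$ over primes $p\le y$ not dividing $M$, with real coefficients $|a_p|\le2p^{-1/2}$ and $|b_p|\le1/p$. Suppose that $y^{2r}\le n^{1/120}$. Expand $P^{2r}$ by the Hecke relations and apply (\ref{3.1}). The main term is the $2r$-th moment in the model in which the $\lambda_f(p)$ are independent Sato-Tate variables. Unless the sum is empty, the error is $O((10y^2)^{2r}M^{-1/2})=O(1)$. In this model the summands have mean zero and variance $a_p^2+b_p^2$, so $\cosh(uP)$ has mean $O_u(\exp(\frac12u^2\sum a_p^2))$. Since $(uP)^{2r}\le(2r)!\cosh(uP)$, we obtain for $u,T>0$ the bound
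\begin{equation}\label{3.2}
\E1_{P\ge T}\ll_uT^{-2r}+(2r)!\,(uT)^{-2r}\exp\Bigl(\tfrac12u^2\sum a_p^2\Bigr).
\end{equation}

Next we use Chandee's inequality \cite[Theorem 2.1]{Cha}. For each of our three $L$-functions, with local roots $\alpha_1(p),\alpha_2(p)$, and for $e^2\le x\le n$, it states that
$$\log|L(\tfrac12)|\le\Re\sum_{p^j\le x}\frac{\alpha_1(p)^j+\alpha_2(p)^j}{jp^{j/2+j/\log x}}\frac{\log(x/p^j)}{\log x}+O\Bigl(\frac{\cL}{\log x}\Bigr).$$
The terms with $j\ge3$ contribute $O(1)$. Each prime dividing $M_0$ contributes $O(1)$, and each $p|M_1$ contributes $O(1/p)$, as its local roots are at most $p^{-1/2}$ in modulus. At unramified primes, $\alpha_1(p)^2+\alpha_2(p)^2=\lambda_f(p^2)-1$. Hence, on writing $U(f)=\log\cM(f)+\log\cL-C\omega(M_0)$, we have for $f\in\cF$ the bound
\begin{equation}\label{3.3}
U(f)\le P+O(\cL/\log x+\log\log\cL).
\end{equation}
Here $P$ is a sum of the above kind over $p\le x$, with $|a_p|\le(1+\frac12\chi(p)+\frac12\eta(p))p^{-1/2}$. Since $\chi$, $\eta$ and $\chi\eta$ are non-principal, (\ref{2.1}) gives
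$$\sum a_p^2\le\tfrac32\log\cL+O(\log\log\cL).$$
The choice $x=\cL$ shows that $U(f)\ll\cL/\log\cL$.

Now let $\frac34\log\cL\le V\ll\cL/\log\cL$, and hold $\eps$ fixed. Take $x=n^{1/(\eps V)}$, and write $P=P_1+P_2$, where $P_1$ contains the primes up to $n^{1/(240V)}$. If $U(f)\ge V$, then (\ref{3.3}) shows that either $P_1\ge(1-C\eps)V$ or $P_2\ge\eps V$. To the first event apply (\ref{3.2}) with $uT=(1+\eps)V$ and $r=\lfloor uT/2\rfloor$. By Stirling's formula, its weight is $O(V\cL^{3/4+C\eps}e^{-(1+\eps)V})$. For $P_2$ one has $\sum a_p^2\ll_\eps1$. Taking $r=\lfloor\eps V/240\rfloor$ and $u$ large in terms of $\eps$, we find that the second event has weight $O(e^{-2V})$. Integration against $e^V\,dV$ yields $\E1_\cF e^{U}\ll\cL^{3/4+C\eps}$, and the lemma follows.
\end{proof}

\section{Quadric fibres: toric periods}
Fix a typical $s$. Let $Q=x^2+y^2+3sw^2$ and $\Lambda=2\Z\times2\Z\times(2,s)\Z$. The map $(x_1,x_2,u)\mapsto(2x_1,2x_2,2u-s)$ identifies the solutions of (\ref{2.2}) with the vectors $v\in\Lambda$ for which $Q(v)=N$, and it does the same over each $\Z_p$. On the real ellipsoid $Q(v)=N$, put $\zeta(v)=w\sqrt{3s/N}\in[-1,1]$. Let $P_\ell$ be the Legendre polynomial of degree $\ell$. The object of this section is the following estimate.

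\begin{lemma}\label{lemma4.1}
For typical $s$ and $0\le\ell\le\cL^{1/2}$, one has
$$\sum_{v\in\Lambda,\ Q(v)=N}P_\ell(\zeta(v))=1_{\ell=0}\,\rho^*(s)+O\bigl((\ell+1)XZ^C\cL^{-1/5}\bigr).$$
\end{lemma}

If $\rho^*(s)=0$, then (\ref{2.2}) is locally insoluble and there is nothing to prove. Otherwise there is a rational vector $v_0$ with $Q(v_0)=N$. The group $G={\rm SO}(Q)$ is the projective unit group of a definite quaternion algebra. The stabilisers $T$ of $v_0$ and $H$ of $(0,0,1)$ are the tori attached to $E$ and to $\Q(i)$. Let $K_p$ be the stabiliser of $\Lambda_p$, and put $K=\prod_pK_p$. We give all adelic quotients their probability measures, and write $\cP_T(\phi)$ for the mean of $\phi$ over $T(\Q)\backslash T(\A)$.

The sum in Lemma \ref{lemma4.1} is $F(1)$, where
$$F(g)=\sum_{v\in\Q^3,\ Q(v)=N}P_\ell(\zeta(g_\infty^{-1}v))\prod_p1_{\Lambda_p}(g_p^{-1}v).$$
This function lies in the finite-dimensional space of functions on $G(\Q)\backslash G(\A)/H(\R)K$ belonging to the representation of $G(\R)$ of dimension $2\ell+1$. Take an orthonormal basis of this space consisting of pure tensors $\phi$ in automorphic representations. Then
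\begin{equation}\label{4.1}
F(1)=\sum_\phi\langle F,\phi\rangle\phi(1).
\end{equation}
Since $\Z[i]$ is principal, we have $\phi(1)=\cP_H(\phi)$. When $\ell=0$, Siegel's theorem gives $\langle F,1\rangle=\rho^*(s)$. Unfolding by means of Witt's theorem, we therefore find in general that
\begin{equation}\label{4.2}
\langle F,\phi\rangle=\rho^*(s)\int P_\ell(\zeta(v_\infty))\overline{\cP_T(g_v\phi)}\,dv.
\end{equation}
Here $v=g_v^{-1}v_0$ runs over the product of the real ellipsoid and the sets $\Lambda_p(N)=\{v\in\Lambda_p:Q(v)=N\}$, each carrying the invariant measure normalised to have mass one.

The one-dimensional representations are quadratic characters of the spinor norm. Those fixed by $K$ are unramified at all odd $p$, because $x^2+y^2$ represents every $p$-adic unit. The period $\cP_T$ of such a character vanishes unless the character is trivial or equal to $\eta$. As $s$ is typical, $\eta$ ramifies at an odd prime. So only the constant function contributes, and it gives the main term.

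Every other $\phi$ lies in a representation $\pi$ of multiplicity one, which corresponds by Jacquet-Langlands to a newform $f$ of weight $2\ell+2$ and trivial character. We use Waldspurger's formula \cite{Wal} in the form given in \cite[Theorem 1.4]{YZZ}. For a pure tensor $\phi\in\pi$ with unit local components, it reads
\begin{equation}\label{4.3}
|\cP_T(\phi)|^2=\frac{c\,L(\frac12,f)L(\frac12,f\otimes\eta)}{|D_E|^{1/2}L(1,\eta)^2L(1,\ad f)}\,I_\infty(\phi_\infty)\prod_p\nu_pI_p(\phi_p),
\end{equation}
where $c>0$ is absolute, $D_E$ is the discriminant of $E$, and
$$I_p(\phi_p)=\int_{T(\Q_p)}\langle t\phi_p,\phi_p\rangle\,dt,\qquad\nu_p=\frac{L_p(1,\eta)L_p(1,\ad f)}{\zeta_p(2)L_p(\frac12,f)L_p(\frac12,f\otimes\eta)}.$$
The measures give volume one to $T(\R)$ and to the image of ${\mathcal O}_{E,p}^\times$, so that $I_\infty\le1$. The Hermitian forms $I_p$ are non-negative, and $\nu_p\asymp1$ by Deligne's bound. Moreover, $\nu_pI_p(\phi_p)=1$ when $G(\Q_p)$ is split and $\phi_p$ is fixed by the units of a maximal order containing ${\mathcal O}_{E,p}$. This includes the case of ramified $E$, in which $I_p=1+\lambda_f(p)\sqrt p/(p+1)$. The same formula applies to $H$, with $\chi$ in place of $\eta$.

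Let $J_p$ be $\beta_p$ times the mean of $(\nu_pI_p(g_v\phi_p))^{1/2}$ over $v\in\Lambda_p(N)$. Let $J_p'$ be the factor $(\nu_pI_p(\phi_p))^{1/2}$ formed with the torus $H$. Denote by $M$ the level of $f$, by $b_p$ the $p$-part of $b$, and by $s_1$ the product of the primes dividing $s$ that are not bad.

\begin{lemma}\label{lemma4.2}
\emph{(a)} If $p$ is bad, then $J_p$, $J'_p$, $p^{v_p(M)}$ and $\dim\pi_p^{K_p}$ are all $O(b_p^C)$.

\emph{(b)} If $p$ is not bad, then $\dim\pi_p^{K_p}=1$. If also $p|M$, then $p|s_1$ and $p\|M$, and the Atkin-Lehner sign of $f$ at $p$ depends only on $p$.

\emph{(c)} If $p\nmid6s$, then $J_p'=1$. If $p|s_1$, then $J_p'\ll1$, and $J_p'\le1+O(1/p)$ when $p|M$.

\emph{(d)} Let $p$ be not bad, with $p\nmid h$. If $p\nmid s$, then $J_p=\beta_p$. If $p|s$, then $J_p\ll1$, and $J_p\le\sqrt2+O(1/p)$ when $p|M$.

\emph{(e)} If $p^{c_0}\|h$ with $c_0\ge1$, then $J_p\ll(c_0+1)p^{-c_0/2}$, except that this bound is to be multiplied by $p^{1/2}$ when $p|s$ and $p\nmid M$.
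\end{lemma}

\begin{proof} Let $p$ be bad. Then $\Lambda_p$ has index $O(b_p)$ in a maximal lattice, so $K_p$ contains a principal congruence subgroup of level $O(b_p^C)$. This bounds the conductor and the dimension. For a compact torus one has $I_p\le2$. For a split torus we use temperedness: by \cite{CHH}, one has $\langle g\phi_p,\phi_p\rangle\ll b_p^C(j+1)p^{-j/2}$ when $g$ moves the base vertex of the Bruhat-Tits tree a distance $j$. This distance is at least the translation length of $g$. Summing over translation lengths gives $I_p\ll b_p^C$ for every split torus. Since $\beta_p\ll b_p$, part (a) follows.

Now let $p$ be not bad, and put $\iota=v_p(s)\in\{0,1\}$ and $c_0=v_p(h)=\lfloor v_p(sN)/2\rfloor$. Note that $\nu_p=1+O(1/p)$ when $p\|M$. If $\iota=1$ and $c_0=0$, then $E$ is ramified, $I_p\le2$ and $\beta_p\le1+1/p$. Thus the case $p|s$ of (d) will follow from (b).

Suppose first that $\iota=1$ and $p\equiv3\mmod4$. Then $Q$ is anisotropic and $K_p=G(\Q_p)$. Hence $\pi_p$ is trivial and $f$ is Steinberg at $p$, which gives (b) and (c). Each $(x,y,w)\in\Lambda_p(N)$ has $p^{c_0}|(x,y)$, and so $p^{2c_0}|N-3sw^2$. Therefore $\beta_p\ll p^{-c_0}$, and (e) follows from $I_p\le2$.

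In all other cases we may identify $G(\Q_p)$ with ${\rm PGL}_2(\Q_p)$ and $\Lambda_p$ with the set of matrices
$$v=\begin{pmatrix}p^\iota z&x\\ p^\iota y&-p^\iota z\end{pmatrix}\quad(x,y,z\in\Z_p),$$
in such a way that $Q$ is a unit multiple of $xy+p^\iota z^2$. Then $K_p$ is the stabiliser of a vertex of the tree when $\iota=0$, and of an unoriented edge when $\iota=1$. There are two possibilities for $\pi_p$. If it is unramified, there is a unit vector attached equivariantly to each vertex. In this case $\phi_p$ is such a vector when $\iota=0$, and a bounded multiple of the sum of two adjacent ones when $\iota=1$. Otherwise $\iota=1$ and $\pi_p$ is the unramified twist of the Steinberg representation with Atkin-Lehner sign $+1$. The translates of $\phi_p$ are then attached to the edges, and those around any vertex sum to zero. This proves (b).

Define the \emph{core} of a torus to be the set of vertices whose maximal orders contain its ring of integers. This is a vertex, an edge or a line, according as $\eta(p)=-1,0$ or $1$. The torus acts transitively on the vertices at distance $c$ from the core, and it acts trivially modulo the null space of the seminorm $I_p^{1/2}$. In the unramified case, all vertices at distance $c$ therefore define a single class $u_c$, and the Hecke relation gives
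$$(p-\eta(p))u_1=(\lambda_f(p)\sqrt p-1-\eta(p))u_0,\qquad pu_{c+1}=\lambda_f(p)\sqrt p\,u_c-u_{c-1}.$$
As $I_p(u_0)\ll1$ and $|\lambda_f(p)|\le2$, we obtain $I_p(u_c)^{1/2}\ll(c+1)p^{-c/2}$. In the Steinberg case, let $u_c$ be the class of the edges whose farther end is at distance $c$. Then $(p-\eta(p))u_1=-(1+\eta(p))u_0$ and $pu_{c+1}=-u_c$. Here $I_p(u_0)\le2$ for a ramified torus, and $I_p(u_0)=\sum_{j\in\Z}(-p)^{-|j|}\le1$ for a split one. So $I_p(u_c)^{1/2}\ll p^{-c}$.

The vertex or edge fixed by $K_p$ lies in the core of $H$, and (c) follows. Next, $I_p(g_v\phi_p)$ is the integral formed with $\phi_p$ and the stabiliser of $v$, whose ring of integers is $\Z_p[p^{-c_0}v]$. Put $j(v)=\min\{v_p(x),v_p(y)\}$. From the shape of the matrix $v$, the base vertex, or the farther end of the base edge, lies at a distance between $c_0-j(v)$ and $c_0$ from the core. This completes (d). It also gives
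$$I_p(g_v\phi_p)^{1/2}\ll(c_0+1)p^{(j(v)-c_0)/2},$$
with an extra factor $p^{1/2}$ when $\iota=1$ and $\pi_p$ is unramified. The density of solutions of $xy=m$ with $p^j|(x,y)$ is at most the number of $i\ge2j$ with $p^i|m$. Any congruence $p^\iota z^2\equiv N'\mmod{p^i}$ holds on a set of measure $O(p^{-\lfloor i/2\rfloor})$. Hence the vectors with $j(v)\ge j$ contribute $O(p^{-j})$ to $\beta_p$, and (e) follows on summing over $j$.
\end{proof}

\begin{proof}[The proof of Lemma \ref{lemma4.1}]
By Lemma \ref{lemma4.2} we have $M=M_0M_1$, where $M_0\ll b^C$ is composed of bad primes and $s_1=dM_1$ for some $d$. Each $f$ arises from $O(b^C)$ vectors $\phi$. Also $|D_E|\ge sN/(bh^2)$, and $\beta_p\le1$ when $p\|N$ and $p\nmid6s$. We apply (\ref{4.3}) to both tori. Then (\ref{2.1}), (\ref{4.2}) and Lemma \ref{lemma4.2} give
$$\langle F,\phi\rangle\phi(1)\ll\frac{(N/s)^{1/2}}{(sN)^{1/4}}Z^C\cL^\eps\,2^{\omega(M_1)/2}C^{\omega(d)}(d,h)^{1/2}\frac{\cM(f)}{L(1,\ad f)}.$$
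Substitute this into (\ref{4.1}) and apply Lemma \ref{lemma3.1}. The levels $M\ge n^{1/10}$ contribute
$$\ll(\ell+1)(sN)^{1/4}Z^C\cL^{\eps-1/4}\sum_{d|s_1}C^{\omega(d)}(d,h)^{1/2}d^{-1}.$$
The last sum is $O(\tau(h)^C\cL^\eps)$, and $(sN)^{1/4}\ll X$. The smaller levels contribute $O(Xs^{-1/2}n^{1/10+\eps})$, which is negligible because $s>n^{1/4}$.
\end{proof}

\section{The asymptotic formulae}
\begin{proof}[The proof of Theorem \ref{theorem1.1}]
The condition $0<u<s$ confines $\zeta(v)$ to an interval $I\subseteq[-1,1]$, and $\rho(s)=\frac12|I|\rho^*(s)$. Selberg's trigonometric majorants and minorants, with $\zeta=\cos\theta$, provide polynomials $P^-\le1_I\le P^+$ of degree at most $Z$ for which $\int_{-1}^1(P^+-P^-)\,d\zeta\ll1/Z$. Their $\ell$-th Legendre coefficients are $O(\ell+1)$. For typical $s$, Lemma \ref{lemma4.1} therefore gives
$$r(s)-\rho(s)\ll\rho^*(s)/Z+XZ^C\cL^{-1/5}.$$
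By Lemma \ref{lemma2.1}, we have $\sum_s\rho^*(s)\ll X^2\cL^\eps$. Choose $\delta_0$ so small that $Z^{C+1}\le\cL^{1/5}$. With Lemma \ref{lemma2.2}, we conclude that $\sum_s|r(s)-\rho(s)|\ll X^2Z^{-1/5}$. The theorem now follows from (\ref{2.3}) and Lemma \ref{lemma2.3}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
We have $R_\bfk(n)=\sum_\bfy R(m_\bfy)$, where $m_\bfy=n-\sum_jy_j^{k_j}$ is restricted to be positive. Apply Theorem \ref{theorem1.1} to each term, and use (\ref{2.5}) to truncate $\grS(m_\bfy)$ at $q\le\exp(\cL^{1/2})$. The total error is $O(n^{\beta-1}\cL^{-\delta})$. The weight $m_\bfy^{2/3}$ is monotonic in each variable. On splitting $\bfy$ into classes modulo $q$ and evaluating Dirichlet's integral, we get
$$\sum_\bfy A(q;m_\bfy)m_\bfy^{2/3}=A_\bfk(q)\frac{\Gamma(\frac53)\prod_j\Gamma(1+1/k_j)}{\Gamma(\beta)}n^{\beta-1}+O(qn^{\beta-1-1/\max k_j}).$$
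Here $A_\bfk(q)$ is the mean of $A(q;m_\bfy)$ over $\bfy$ modulo $q$, which is the $q$-th term of $\grS_\bfk(n)$. The proportion of $\bfy$ with $p|m_\bfy$ is at most $k_1/p$. So (\ref{2.4}) gives $A_\bfk(p)\ll p^{-3/2}$ and $\sum_qq^{1/8}|A_\bfk(q)|\ll1$, and the series may be completed. Each of its Euler factors is an average of those considered after (\ref{2.5}), and hence is bounded below. Thus $\grS_\bfk(n)\asymp1$.
\end{proof}

\section{An unconditional argument: large square divisors}
From now on no hypothesis is assumed, and we release the notation introduced in \S\S2--5. We shall put $x_3=A+z$ and $x_4=A-z$, and we need $n-2A^3$ to have a square divisor appreciably larger than the range available to $A$. Write $K=2\lceil\cL^{2/3}\rceil$.

\begin{lemma}\label{lemma6.1}
Let $q\le e^K$ and $a\in\Z$. There are $\gg n^{1/6-\eps}$ integers $A\equiv a\mmod q$ with $0.6X\le A\le0.7X$ having the following properties:

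\emph{(a)} $\omega(A)\le2K$, and every prime dividing $(A,n)$ divides $q$;

\emph{(b)} $n-2A^3=N_0m^2$, where $m$ is squarefree, $(m,6nN_0)=1$ and $m\ge X^{1/2}e^{2K}$;

\emph{(c)} $m=m_1m_2$, where $m_1\ll n^\eps$ has no prime factor below $\cL^3$, and $\omega(m_2)\le\cL^{1/2}$.
\end{lemma}

We show that if a compatible system of roots of $2T^3\equiv n$ always avoided the interval, then it would come from a rational root. The argument is in the spirit of Furstenberg's theorem \cite{Fur} on multiplicatively invariant sets, and the patching of local approximations resembles that in \cite{MRT}.

If $n$ is not twice a cube, put $\Psi(T)=2T^3-n$, and call a prime \emph{admissible} if $p\nmid6nq$ and $p\equiv2\mmod3$. If $n=2c^3$, put $\Psi(T)=T^2+cT+c^2$, and require instead that $p\nmid 6nq$ and $p\equiv1\mmod3$. In either case $\Psi$ divides $2T^3-n$, has no rational root, and has a root in $\Z_p$ for every admissible $p$.

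Let $S=\lceil\cL^{1/8}\rceil$. By the box principle, there is a $y\in[\cL^3,2\cL^3]$ such that $[y,y+y/K]$ contains disjoint sets $\cP_1,\ldots,\cP_K$, each consisting of $S$ admissible primes. Choose $p_i\in\cP_i$ independently and uniformly at random. For $I\subseteq\{1,\ldots,K\}$, put
$$u_I=\prod_{i\in I}p_i\in[y^{|I|},3y^{|I|}]\quad\text{and}\quad f_I(\alpha)=\E\,e(\alpha u_I^2).$$
We omit the suffix when $I$ is the whole set, and write $D=y^K$.

\begin{lemma}\label{lemma6.2}
There is an absolute constant $\sigma>0$ such that, whenever $|f(\alpha)|\ge D^{-\sigma}$, one has $\|r\alpha\|\le D^{-3/2}$ for some natural number $r\le D^{1/2}$.
\end{lemma}

\begin{proof} We use the following theorem of Bourgain \cite{Bou}. Given $\gamma>0$, there are $k\in{\mathbb N}$ and $\eps_0,\theta>0$ with this property. Let $A_1,\ldots,A_k\subseteq\Z/r\Z$ satisfy $|A_i|>r^\gamma$, and suppose that for each $r_1|r$ with $r_1>r^{\eps_0}$, every class modulo $r_1$ contains fewer than $r_1^{-\gamma}|A_i|$ elements of $A_i$. Then for $(a,r)=1$, the mean of $e(ax_1\cdots x_k/r)$ over $x_i\in A_i$ is $O(r^{-\theta})$. We take $\gamma=1/200$, suppose as we may that $\eps_0,\theta\le1/100$, and put $k_0=k+12/\eps_0$.

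Let $(a,r)=1$, where $r^{k_0}\le y^{|I|}$ and $r$ has no prime factor below $y$. We claim that
\begin{equation}\label{6.1}
f_I(a/r)\ll y^{k_0}r^{-\theta/2}.
\end{equation}
At most $\log r/\log y$ of the sets $\cP_i$ contain a prime factor of $r$. Fix the corresponding $p_i$. This determines the reduced denominator $r'=r/(r,u_I^2)$. Suppose that $r'\ge y^{k_0}$, and write $b(x)=\lfloor\log x/(3\log y)\rfloor$. Form $k$ blocks, each of $b(r')$ of the remaining indices in $I$, and fix all other variables. If $r_1|r'$ and $r_1\ge y^{12}$, then the square of a product of $b(r_1)$ primes from a block is smaller than $r_1$. Since $S\ge y^{1/25}$, the square of the product over the whole block lies in a given class modulo $r_1$ with probability at most $S^{-b(r_1)}\le r_1^{-1/100}$. These squares are distinct modulo $r'$, so Bourgain's theorem applies. Whatever the size of $r'$, the conditional mean is thus $O(y^{k_0}(r')^{-\theta})$. Finally, $(2y)^{2\theta}\le S$, so $\E(r,u_I^2)^\theta\le e^{\omega(r)}\le r^{\theta/2}$. This proves (\ref{6.1}).

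Next we bound $J_l(I)=\int_0^1|f_I(\alpha)|^{2l}\,d\alpha$ by the classical $p$-adic iteration (compare \cite[Chapters 5 and 12]{Vau}). Suppose that $|I|\ge K/64$. Partition $I$ into $I'$ and $I''$, with $|I''|=\lfloor|I|/(3k_0)\rfloor$, and put $w=u_{I''}$ and $l_0=\lceil3/\theta\rceil$. By H\"older's inequality, orthogonality and (\ref{6.1}),
\begin{align*}
J_{l+l_0}(I)&\le\max_w\int_0^1|f_I(\alpha)|^{2l_0}|f_{I'}(w^2\alpha)|^{2l}\,d\alpha\\
&\le J_l(I')\max_ww^{-2}\sum_{a=1}^{w^2}|f_I(a/w^2)|^{2l_0}\ll y^{C-2|I''|}J_l(I').
\end{align*}
Starting from $|I|=K/2$, a bounded number of steps leaves fewer than $K/64$ indices. Hence $J_l(I)\le D^{-15/16}$ for some absolute $l$, whenever $|I|=K/2$.

Split the indices into two halves and apply H\"older's inequality twice. This gives $|f(\alpha)|^{4l^2}\le|\sum_{i,j}\mu_i\mu'_je(\alpha ij)|$, where $\mu$ and $\mu'$ are the Fourier coefficients of $|f_I|^{2l}$ for the two halves. They are supported on integers of size $O(D)$, and their square sums are at most $D^{-15/16}$. By Dirichlet's theorem, there are coprime $a$ and $r\le D^{3/2}$ with $|r\alpha-a|\le D^{-3/2}$. Vinogradov's bilinear estimate then yields
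$$|f(\alpha)|^{4l^2}\ll D^{-15/16}(D^2/r+D+r)^{1/2}\log D.$$
If $r>D^{1/2}$, this is $O(D^{-1/6})$. The lemma follows with $\sigma=1/(32l^2)$.
\end{proof}

\begin{proof}[The proof of Lemma \ref{lemma6.1}]
Let $W_0=n^{o(1)}$ be the product of all the primes in the sets $\cP_i$, and put $Y=\exp(\cL^{1/2})$. Let $L$ be the least integer with $W_0Y^L\ge3DX^{1/2}e^{2K}$, so that $L\sim\frac16\cL^{1/2}$. Choose $L$ disjoint quadruples of admissible primes in $[Y,2Y]$. Let $W$ range over the products of $W_0$ with one prime from each quadruple. Each of the numbers $m=W/u$ satisfies (c), with $m_1=W_0/u$, and also
$$X^{1/2}e^{2K}\le m\le X^{1/2}e^{3K}.$$
Call the primes in the $\cP_i$ and in the quadruples \emph{selected}.

Put $K_1=\lceil K/\sqrt{\log\cL}\,\rceil$ and $U=y^{2K_1}$, so that $e^K=U^{o(1)}$ and $U=D^{o(1)}$. Let $\Pi$ be the product of the primes $p\le U$ with $p\nmid q$. Choose $\xi\equiv a\mmod q$ so that $p^3|\Psi(\xi)$ for selected $p$, and $p|\xi$ for all other $p|\Pi$. We call $m$ \emph{successful} if there is an integer
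\begin{equation}\label{6.2}
A=\xi+qm^2j\in[0.6X,0.7X]\quad\text{with}\quad(j,\Pi)=1.
\end{equation}
We claim that for some $W$, the number $W/u$ is successful with probability at least $e^{-8K}$.

The linear sieve supplies weights $|\lambda_d|\le1$, supported on $d|\Pi$ with $d\le U^3$, such that $\sum_{d|j}\lambda_d\le1_{(j,\Pi)=1}$ and $\sum\lambda_d/d\gg1/\log U$. Fix a smooth non-zero function $0\le\psi\le1$ supported in $[0.6,0.7]$. By Poisson summation,
$$\E\,m^2\sum_{A\equiv\xi\mmod{qdm^2}}\psi\Bigl(\frac AX\Bigr)=\frac X{qd}\sum_{h\in\Z}\int\psi(x)f\Bigl(\frac{h(\xi-xX)}{qdW^2}\Bigr)\,dx.$$
Since $qdm^2\le XU^4$, two partial integrations bound the integral by $O(U^8/h^2)$. Suppose that all values of $f$ occurring here with $1\le h\le U^9$ are at most $U^{-10}$ in modulus. Then the sum over $h$ is $\int\psi+O(1/U)$, and summation against $\lambda_d$ gives a total $\gg X/(q\cL)$. Each $m$ admits at most one $A$, and $m^2\le Xe^{6K}$, so the claim holds for this $W$.

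If the claim fails, then Lemma \ref{lemma6.2} applies for every $W$. It gives $\|rh(\xi-xX)/(qdW^2)\|\le D^{-3/2}$ for some $r\le D^{1/2}$, $1\le h\le U^9$, $d\le U^3$ and $x\in[0,1]$. Thus there are integers $a_W$ and $b_W=rh$ with
$$a_W\equiv b_W\xi\mmod{W^2},\quad|a_W|\le XD^{2/3},\quad1\le b_W\le D^{2/3}.$$
When $W$ and $W'$ differ in just one prime, $a_Wb_{W'}-a_{W'}b_W$ is divisible by $(W,W')^2\ge XD^2$, and so vanishes. All the fractions $a_W/b_W$ therefore have a common value $a_0/b_0$, say in lowest terms. Consider four values of $W$ for which the numbers $W/W_0$ are pairwise coprime. We see that $a_0-b_0\xi$ and $\Psi(\xi)$ have a common divisor of size at least $(X/(W_0^2D))^4=n^{4/3-o(1)}$. This divides the non-zero integer $b_0^3\Psi(a_0/b_0)$, which is $O(nD^2)$. The contradiction proves the claim.

Take such a $W$. Since $e^{-8K}S^{K_1}>\cL$, we may fix the $p_i$ with $i>K_1$ so that more than $\cL$ choices of $p_1,\ldots,p_{K_1}$ are successful. In (\ref{6.2}) one has $v_p(A-\xi)=2v_p(m)$ for each selected $p$, so the resulting integers $A$ are distinct. The difference of two of them is a multiple of $(m,m')^2\ge m^2/(9U)>X/U$, and hence has no prime factor exceeding $U$. As $n$ has fewer than $\cL$ prime factors exceeding $U$, one of these integers $A$ is divisible by none of them.

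A prime $p\le U$ dividing this $A$ either divides $q$, or is selected and does not divide $m$. Hence $\omega(A)\le\omega(q)+K+3L+\cL/\log U\le2K$, and (a) holds. For $p|m$ we have $p^3|n-2\xi^3$ and $p\nmid A^2+A\xi+\xi^2$, so that $p^2\|n-2A^3$. This gives (b).

Finally, there are enough admissible primes in $[Y,2Y]$ to form $L$ families, each of at least $Y\cL^{-2}$ quadruples, with all quadruples disjoint. Taking one quadruple from each family, we obtain $(Y\cL^{-2})^L=n^{1/6-o(1)}$ pairs $(A,m)$ with distinct $m$. Each $A$ occurs at most $\tau(n-2A^3)\ll n^\eps$ times, and the lemma follows.
\end{proof}

\section{An unconditional argument: forms of large level}
By the theorems of Landau and Page (see \cite[Chapter 11]{MV}), one has $L(1,\psi)\gg1/\cL$ for all primitive quadratic characters of conductor at most $n^2$, with at most one exception. Let $q_0$ be a product of $\lceil4\cL^{1/2}\rceil$ distinct primes from $[\cL^2,2\cL^2]$ dividing neither $n$ nor the exceptional conductor. Apply Lemma \ref{lemma6.1} with $q=48q_0^2$, choosing an odd $a$ so that
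$$a\equiv q_0\mmod{q_0^2},\quad3\nmid a(n-2a^3),\quad n-2a^3\equiv1,2,3\text{ or }4\mmod{32}.$$
Fix one of the resulting integers $A$. Put $B=6A$ and $N=n-2A^3=N_0m^2$, so that $N\asymp X^3$ and $(N,3A)=1$. We shall count the representations of $N$ by $Q=x^2+y^2+Bz^2$ on the lattice $\Lambda=\Z^3$.

The local density is at least $1-1/p$ at each odd $p|BN$. At $2$ it is $\gg1$, since $N-y^2-Bz^2$ is $1$ modulo $8$ or $4$ modulo $32$ for suitable classes of $y,z$ modulo $32$. The conductor of $\Q(\sqrt{-BN})$ is divisible by $q_0$, so it is not exceptional. Siegel's formula therefore shows that the $N$-th coefficient of the genus theta series satisfies
\begin{equation}\label{7.1}
\widehat\theta_{\rm gen}(N)\gg X\cL^{-2}.
\end{equation}

Let $\Theta$ be the span of the theta series of the lattices in the genus of $\Lambda$. These have weight $\frac32$ on $\Gamma=\Gamma_0(4B)$, and we use the norm $\|G\|^2=\int_{\Gamma\backslash{\mathbb H}}|G|^2y^{-1/2}\,dx\,dy$. The form $Q$ represents all $p$-adic units for every $p$, so its genus is a single spinor genus (see \cite[\S102]{OM}). By \cite{SP}, the difference $g=\theta_\Lambda-\theta_{\rm gen}$ is then the cuspidal projection of $\theta_\Lambda$, and it is orthogonal to the unary theta series. On the space of such cusp forms, the Shimura lift and Deligne's bound show that $T(p^2)$ has norm at most $2\sqrt p$ for $p\nmid B$. Also, $T(p^2)$ maps the theta series of a lattice to the sum of those of its $p+1$ neighbours. For $d|m$, put
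$$\cT_d=\prod_{p|d}\Bigl(T(p^2)-\Bigl(\frac{-BN_0}p\Bigr)\Bigr).$$
Then $\cT_mg\in\Theta$, its $N_0$-th coefficient is $\widehat g(N)$, and
\begin{equation}\label{7.2}
\|\cT_mg\|^2\le9^{\omega(m_2)}m_2\|\cT_{m_1}g\|^2.
\end{equation}

Let $\Lambda_1$ lie in the genus. Write $(x,v)=Q(x+v)-Q(x)-Q(v)$, and let $\Lambda_1'$ be the dual lattice. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in{\rm SL}_2(\Z)$ with $c>0$, Poisson summation gives
\begin{gather*}
(c\tau+d)^{-3/2}\theta_{\Lambda_1}(\gamma\tau)=\sum_{v\in\Lambda_1'}\phi_\gamma(v)e(Q(v)\tau),\\
\phi_\gamma(v)=\frac{e(-3/8)}{(8Bc^3)^{1/2}}\sum_{x\in\Lambda_1/c\Lambda_1}e\Bigl(\frac{aQ(x)+(x,v)+dQ(v)}c\Bigr).
\end{gather*}
The function $\phi_\gamma$ is periodic modulo $\Lambda_1$. On squaring out, and on translating $x$ by $cu$ with $u\in(4B/(c,4B))\Lambda_1'$, one finds that
\begin{equation}\label{7.3}
|\phi_\gamma(v)|^2\ll\frac{(c,B)}B,\quad\text{and}\quad\phi_\gamma(v)=0\ \text{ unless }\ \frac{4Bv}{(c,4B)}\in\Lambda_1.
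\end{equation}

The next lemma extends Golubeva's bound \cite{Gol} for $\|g\|$ in the case of prime $A$. The number $m_1$ has too many prime factors for Deligne's bound to be used here.

\begin{lemma}\label{lemma7.1}
One has $\|\cT_{m_1}g\|^2\ll m_1X^{1/2}\cL^6$.
\end{lemma}

\begin{proof} The form $\cT_{m_1}g$ is the cuspidal projection of $\cT_{m_1}\theta_\Lambda$. Let $a_\gamma(\nu)$ be the Fourier coefficients of the latter at $\gamma\in\Gamma\backslash{\rm SL}_2(\Z)$. Its inner products with cusp forms are unchanged if we delete the constant terms above height $1$. Enlarge the standard fundamental domain to a strip, and apply Parseval's identity over the width of each cusp. This gives
$$\|\cT_{m_1}g\|^2\ll\sum_\gamma\Bigl(|a_\gamma(0)|^2+\sum_{\nu>0}|a_\gamma(\nu)|^2\nu^{-1/2}e^{-\nu}\Bigr).$$

Now $\cT_{m_1}\theta_\Lambda$ is a signed sum of theta series. The lattices involved equal $\Lambda$ away from $m_1$, and equal $\Lambda$ or one of its neighbours at each $p|m_1$. Their dual vectors have the shape $v=(x,y,z/B)/(2m_1)$ with $x,y,z\in\Z$. Writing $k=x^2+y^2$, we have $Q(v)=\nu=(Bk+z^2)/(4Bm_1^2)$. A vector outside $\Lambda_p$ lies in at most one neighbour, and a vector of $\Lambda_p\setminus p\Lambda_p$ in at most two. So $v$ occurs at most $w(k,z)=\prod_{p|m_1}w_p$ times, where $w_p=0$ if $p^2\nmid Bk+z^2$, and otherwise
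$$w_p=\begin{cases}1,&\text{when $p\nmid z$,}\\ p+2,&\text{when $p^2|z$ and $p^4|k$,}\\ 3,&\text{in the remaining cases.}\end{cases}$$
For $\Delta|A$ there are $O(\cL A/\Delta)$ cosets with $(c,A)=\Delta$, and for these (\ref{7.3}) forces $\Delta|z$. The constant terms contribute $O(n^\eps)$ in total. Let $r_2(k)$ count the representations of $k$ as a sum of two squares. It suffices to show that
\begin{equation}\label{7.4}
\sum_{\nu>0}\frac{e^{-\nu}}{\nu^{1/2}}\Bigl(\sum_{\substack{Bk+z^2=4Bm_1^2\nu\\ \Delta|z}}r_2(k)w(k,z)\Bigr)^2\ll\frac{m_1B^{1/2}\cL^4}\Delta+n^\eps.
\end{equation}

Expand the square. When $k\ne k'$, the equation $z^2-z'^2=B(k'-k)$ has $O(\tau(B|k-k'|))$ solutions. Since $m_1\ll n^\eps$, such terms contribute $O(n^\eps)$. When $k=k'=0$ we have $z=\pm z'=\Delta m_1j$ and $w^2\le\prod_{p|m_1}(9+(p+2)^21_{p|j})$. These terms contribute
$$\ll B^{1/2}\Delta^{-1}\cL\prod_{p|m_1}\bigl(9+(p+2)^2/p\bigr)\ll m_1B^{1/2}\Delta^{-1}\cL.$$
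When $k=k'\ge1$, split $z$ into classes modulo $m_1^2$ and compare each sum with an integral. The contribution is
$$\ll n^\eps+m_1^{-1}B^{1/2}\Delta^{-1}\cL\sum_{k\ge1}\tau(k)^2\Omega(k)e^{-k/(4m_1^2)},$$
where $\Omega(k)=\prod_{p|m_1}\sum_{z=1}^{p^2}w_p^2$. The factor at $p$ equals $1+(\frac{-Bk}p)$ if $p\nmid k$, vanishes if $p\|k$, and is at most $9p^{v_p(k)/2}$ otherwise. So (\ref{7.4}) will follow from the bound
\begin{equation}\label{7.5}
\sum_{k\le x}\tau(k)^2\Omega(k)\ll x(\log x)^3\quad(x\ge m_1^2).
\end{equation}

Write $k=k_1k_2$, where $k_1|m_1^\infty$ is squarefull and $(k_2,m_1)=1$. The product of the factors $1+(\frac{-Bk}p)$ over $p|m_1$ with $p\nmid k_1$ has mean one as $k_2$ runs over reduced classes modulo $m_1$. When $k_1\le m_1^{1/2}$ we use Shiu's theorem \cite{Shi}, that $\tau(k)^2$ has sum $O(m_1^{-1}x(\log x)^3)$ over $k\le x$ in such a class, provided that $x\ge m_1^{3/2}$. When $k_1>m_1^{1/2}$ we bound the product by $2^{\omega(m_1)}\le k_1^{1/10}$. The sum in (\ref{7.5}) is thus
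$$\ll x(\log x)^3\sum_{k_1}\tau(k_1)^29^{\omega(k_1)}k_1^{-2/5}\ll x(\log x)^3\prod_{p|m_1}(1+Cp^{-4/5}).$$
The last product is bounded, since each $p$ is at least $\cL^3$.
\end{proof}

We next bound a single coefficient by means of Poincar\'e series and Weil's estimate, as in the opening step of \cite{Iwa}. Each prime dividing $q_0$ yields an additional factor $2$.

\begin{lemma}\label{lemma7.2}
Every cusp form $G\in\Theta$ satisfies $2^{\omega(q_0)}|\widehat G(N_0)|^2\ll N_0^{1/2}\|G\|^2$.
\end{lemma}

\begin{proof} Factor the character $(\frac{4B}\cdot)$ of $G$ as $\chi_0\chi_1$, with moduli $4B/q_0$ and $q_0$. Let $\Gamma'=\Gamma_0(4B/q_0)$ act by $G|\gamma=\chi_0(d)j(\gamma,\tau)^{-3}G(\gamma\tau)$, where $j(\gamma,\tau)=(\frac cd)\epsilon_d^{-1}(c\tau+d)^{1/2}$ is the theta multiplier. The vector ${\mathbf G}=(G|\sigma)_{\sigma\in\Gamma\backslash\Gamma'}$ has norm $\|G\|$ on $\Gamma'\backslash{\mathbb H}$. It satisfies ${\mathbf G}|\gamma=\rho(\gamma){\mathbf G}$, where $\rho$ is a unitary representation factoring through ${\rm SL}_2(\Z/q_0\Z)$. Let ${\mathbf a}$ be the coefficient of $e(N_0\tau)$ in ${\mathbf G}$.

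For $\sigma\in\Gamma'$, the function $\phi_\sigma$ is supported on $q_0^{-1}\Lambda_1$, by (\ref{7.3}). Each prime of $q_0$ divides $B$ exactly once, so a vector in this support with $Q(v)\in\Z$ lies in $\Lambda_1$. The Gauss sum $\phi_\sigma(0)$ depends only on the genus, and $|\phi_\sigma(0)|^2=(c,q_0)/q_0$. Summing over $\Gamma\backslash\Gamma'\cong{\mathbb P}^1(\Z/q_0\Z)$, we obtain
\begin{equation}\label{7.6}
|{\mathbf a}|^2=2^{\omega(q_0)}|\widehat G(N_0)|^2.
\end{equation}

We may suppose that ${\mathbf a}\ne0$. The unit vector ${\mathbf v}={\mathbf a}/|{\mathbf a}|$ is fixed under $\rho$ by the integer translations. Put $\psi(x+iy)=e(N_0x)1_{1\le N_0y\le2}$, and form
$${\mathbf P}=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma'}(\psi|\gamma)\,\rho(\gamma)^{-1}{\mathbf v}.$$
Unfolding gives $\langle{\mathbf G},{\mathbf P}\rangle\asymp|{\mathbf a}|N_0^{-1/2}$. We unfold $\|{\mathbf P}\|^2$ in the same way. A term with $c>0$ is supported where $|c\tau+d|^2\le2$, so that $c\le2N_0$ and $|x+d/c|\le2/c$. Hence
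\begin{equation}\label{7.7}
\|{\mathbf P}\|^2\ll N_0^{-1/2}\Bigl(1+\sum_{c\le2N_0,\ (4B/q_0)|c}|{\mathcal K}(c)|/c\Bigr),
\end{equation}
where
$${\mathcal K}(c)=\sum_{ad\equiv1\mmod c}\chi_0(d)\Bigl(\frac cd\Bigr)\epsilon_d^3\,\langle\rho(\gamma)^{-1}{\mathbf v},{\mathbf v}\rangle\,e\Bigl(\frac{N_0(a+d)}c\Bigr).$$

Write $c=c_1c_2$, with $c_1|(2q_0)^\infty$ and $(c_2,2q_0)=1$. The inner product here depends only on the double coset of $\gamma$ modulo $q_0$ under translations. For given $c$, it therefore depends only on $d$ modulo $c_1$. Thus ${\mathcal K}(c)$ is the product of a sum of modulus at most $c_1$ and a Kloosterman sum modulo $c_2$ twisted by a real character. The bounds of Weil and Sali\'e give
$$|{\mathcal K}(c)|\le c_12^{\omega(c_2)}(N_0,c_2)^{1/2}c_2^{1/2}.$$
Now $c_2$ is a multiple of $A/q_0$, and $(A,N_0)=1$. So the sum in (\ref{7.7}) is
$$\ll2^{\omega(A)}\frac{q_0N_0^{1/2}}A\,\cL\sum_{c_1|(2q_0)^\infty}c_1^{-1/2}\sum_{d|N_0}\frac{\tau(d)}{d^{1/2}}\ll4^Kq_0e^{-2K}\exp(C\cL^{1/2})\ll1,$$
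by parts (a) and (b) of Lemma \ref{lemma6.1}. The lemma follows from (\ref{7.6}) and Cauchy's inequality.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
Apply Lemma \ref{lemma7.2} to $\cT_mg$, and use (\ref{7.2}) and Lemma \ref{lemma7.1}. We obtain
$$|\widehat g(N)|^2\ll2^{-\omega(q_0)}9^{\omega(m_2)}N_0^{1/2}mX^{1/2}\cL^6\ll(9/16)^{\sqrt\cL}X^2\cL^6.$$
By (\ref{7.1}), the equation $x^2+y^2+6Az^2=n-2A^3$ has $\gg X\cL^{-2}$ integral solutions, of which $O(n^\eps)$ have $xy=0$. Since $8A^3>n$, every solution has $|z|<A$. Each solution with $x,y>0$ therefore gives a representation
$$n=x^2+y^2+(A+z)^3+(A-z)^3$$
in natural numbers. Summing over the integers $A$ supplied by Lemma \ref{lemma6.1}, we conclude that $R(n)\gg n^{1/2-\eps}$. The bound for $R_\bfk(n)$ follows on summing over those $\bfy$ for which $\sum_jy_j^{k_j}\le n/2$.
\end{proof}

\end{document}
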